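\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sym}{\mathsf{sym}}
\newcommand{\range}{\mathsf{range}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sO}{\mathcal{O}}

\title{A Gramian Construction of Fully Nonlocal Bound Entangled States}
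\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peres conjectured that bipartite quantum states with positive partial transpose (PPT) satisfy every Bell inequality.
The conjecture is false, but its known counterexamples leave open whether it holds for the strongest form of nonlocality, \emph{pseudo-telepathy}, in which entangled players win with certainty a game that classical players sometimes lose.
Our main result is that it fails there as well.
There are PPT states, from which no entanglement can be distilled, that win with probability exactly one games of arbitrarily small classical value.

Our states are degree 4 sum-of-squares pseudomoment matrices over the hypercube.
We build them as Gram matrices, following Bandeira and Kunisky, from a perturbed pair of mutually unbiased bases of $\RR^{20}$.
The hypercube constraints place many product vectors in the kernel, and these give the state steering weight one.
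We then show that every state of steering weight one has a tensor power that exhibits pseudo-telepathy.

As applications, we show that no fixed level of the Doherty--Parrilo--Spedalieri hierarchy rules out pseudo-telepathy, and explain why synchronous games and the magic square could not have served as examples.
\end{abstract}

\tableofcontents

\section{Introduction}

In a nonlocal game $G$, two separated players, Alice and Bob, receive questions $x$ and $y$ and return answers $a$ and $b$.
Without entanglement, their best winning probability is the \emph{classical value}
\begin{equation}
  \omega(G) := \max_{g, h}\ \PP_{x, y}\big[\text{the answers } g(x), h(y) \text{ win on the questions } x, y\big].
\end{equation}
If they share a quantum state $\bm\rho$, they may instead answer by measuring it, which gives the probabilities
\begin{equation}
  \label{eq:born}
  p(a, b \mid x, y) = \Tr\big(\bm\rho\,(\bm A_{a|x} \otimes \bm B_{b|y})\big).
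\end{equation}
The strongest advantage this can confer is to win always although $\omega(G) < 1$.
This is called \emph{pseudo-telepathy} \cite{BBT}, and the magic square game \cite{Mermin} is its best-known instance.
It is equivalent to \emph{full nonlocality}, the absence of any classical component in $p$ \cite{EPR,Liu}.

How much entanglement does such an advantage require?
A natural test case is the class of states with \emph{positive partial transpose (PPT)}.
These may be entangled, but no pure entanglement can be distilled from them \cite{HHH}, and Peres conjectured that they never violate a Bell inequality \cite{Peres}.
This is true for the CHSH inequality \cite{WW,Masanes}.
It was refuted in general by V\'ertesi and Brunner \cite{VB}, shortly after its analogue for steering was refuted in \cite{MGHG}.
Further examples and analysis appear in \cite{YO,PV,SB}.

The violation found in \cite{VB} is of order $10^{-4}$, but its size is not the real issue.
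The PPT property is preserved by tensor products, so repeating a Bell test in parallel and applying a concentration bound \cite{Rao} gives games that a PPT state wins with probability $1 - \epsilon$ and classical players with probability $\epsilon$.
What repetition does not give is certainty.
If $p$ has a classical component of weight $\lambda > 0$, then $n$ independent copies of $p$ have one of weight $\lambda^n > 0$.
Winning with certainty is an algebraic condition on the support of the state, and in the familiar examples it forces distillable entanglement.
Even for pure states, it was only recently shown, by Renner, Lobo, Konderak, Augusiak, and Ac\'in \cite{Renner}, that any entanglement suffices given enough copies.
To our knowledge, it has remained open whether any undistillable bipartite state is fully nonlocal.\footnote{With more than two parties, undistillable states are known to violate Bell inequalities maximally \cite{AH}. The states used there are not PPT across every bipartition.}

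Our approach comes from sum-of-squares (SOS) optimization.
Bandeira and Kunisky \cite{BK} described the degree 4 pseudomoment matrices over $\{\pm 1\}^N$ as Gram matrices, and used this to write them down in closed form for equiangular tight frames.
They also observed that gaps in the degree 4 relaxation produce entangled PPT states.
(Pseudomoments had been used to fool separability tests in \cite{HNW}.)
Nonlocality is not considered in \cite{BK}, but these matrices have exactly the feature that a perfect strategy calls for.
The identity $(\xi_i + \xi_j)(\xi_i - \xi_j) = 0$, valid on the hypercube, puts a \emph{product} vector in the kernel for every pair of coordinates, and so singles out many pairs of outcomes that never occur together.

We turn this into an answer in two steps.
First, we construct a pseudomoment matrix on a subspace that contains nothing resembling a vector of signs, and show that it has the largest possible steering weight.
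Second, we prove that any state with this property becomes fully nonlocal after finitely many copies are taken.
The second step extends the theorem of \cite{Renner} from pure to mixed states.

\section{Main Results}

\subsection{Preliminaries}

\paragraph{Nonlocal games.}
All Hilbert spaces are finite-dimensional, and all sets of questions and answers are finite.
Questions are drawn uniformly and independently.
A \emph{state} is a positive semidefinite (psd) matrix of trace one, and a \emph{measurement} is a family of psd matrices with sum $\bm I$.
We write $\bm\rho^{\Gamma}$ for the transpose of a bipartite state on Alice's factor, and call $\bm\rho$ PPT if $\bm\rho^{\Gamma} \succeq \bm 0$.

\begin{definition}
  A state $\bm\rho$ \emph{wins} a game $G$ if there are measurements $(\bm A_{a|x})_a$ and $(\bm B_{b|y})_b$ for which \eqref{eq:born} vanishes on every losing tuple $(x, y, a, b)$.
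  It is \emph{fully nonlocal} if it wins some game with $\omega(G) < 1$.
\end{definition}

\paragraph{Steering.}
When Alice measures, Bob is left with the unnormalized state
\begin{equation}
  \bm\sigma_{a|x} := \Tr_A\big((\bm A_{a|x} \otimes \bm I)\bm\rho\big).
\end{equation}
We write $S_{a|x}$ for its range and $\bm\Pi_{a|x}$ for the orthogonal projection onto $S_{a|x}$.

\begin{definition}
  A state is \emph{fully steering} if Alice has measurements, indexed by $x \in \sX$ and with outcomes in $\sA$, such that
  \begin{equation}
    \label{eq:steering}
    \bigcap_{x \in \sX} S_{g(x)|x} = \{\bm 0\} \quad \text{for every function } g: \sX \to \sA.
  \end{equation}
\end{definition}
\noindent
In the language of \cite{SNC}, this says that the steering weight is one: no nonzero matrix $\bm\tau \succeq \bm 0$ satisfies $\bm\tau \preceq \bm\sigma_{g(x)|x}$ for some $g$ and all $x$.

\paragraph{Pseudomoment matrices.}
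We use the following form of the degree 4 SOS constraints.

\begin{definition}
  A real array $Y_{ijk\ell}$ indexed by $[N]^4$ is a \emph{degree 4 pseudomoment matrix} if:
  \begin{enumerate}
  \item It is unchanged by permuting its four indices.
  \item The $N^2 \times N^2$ matrix $\bm Y$ with rows $(ij)$ and columns $(k\ell)$ is psd.
  \item $X_{ij} := Y_{ijkk}$ is independent of $k$, and $X_{ii} = 1$.
  \end{enumerate}
  We then say that $\bm Y$ \emph{extends} $\bm X$.
\end{definition}

\begin{proposition}
  \label{prop:state}
  If $\bm Y$ extends $\bm X$, then $\bm\rho_{\bm Y} := \bm Y / N^2$ is a state on $\CC^N \otimes \CC^N$ with $\bm\rho_{\bm Y}^{\Gamma} = \bm\rho_{\bm Y}$.
  Both of its marginals equal $\bm X / N$.
\end{proposition}
\begin{proof}
  The partial transpose exchanges the indices $i$ and $k$, which does not change $\bm Y$.
  We have $\sum_i Y_{iji\ell} = N X_{j\ell}$, and likewise on the other factor.
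  This gives the marginals and the trace.
\end{proof}

\subsection{Full Nonlocality of PPT States}

Our main result is the following.

\begin{theorem}
  \label{thm:main}
  There is a PPT state $\bm\rho$ on $\CC^{20} \otimes \CC^{20}$ such that the PPT state $\bm\rho^{\otimes n}$ is fully nonlocal for all sufficiently large $n$.
  For every $\epsilon > 0$, some tensor power of $\bm\rho$ wins a game $G$ with $\omega(G) \leq \epsilon$.
\end{theorem}
\noindent
The theorem is an existence statement.
Our value of $n$ comes from a compactness argument and is certainly very large, and we do not know the least dimension in which a fully nonlocal PPT state exists.
The proof combines the next three theorems.

\subsection{Steering with Pseudomoment Matrices}

The matrix $\bm Y$ imitates the moments of a random vector of signs lying in $\range(\bm X)$.
We will want this imitation to be far from the truth, in the following sense.

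\begin{definition}
  Let $N$ be even.
  A subspace $W \subseteq \RR^N$ is \emph{uneven} if no nonzero $\bm z \in W$ has more than $N/2$ coordinates of the same absolute value.
  The common value is allowed to be zero.
\end{definition}

\begin{theorem}
  \label{thm:steer}
  Suppose that $\bm Y$ extends $\bm X$ and that $\range(\bm X)$ lies in an uneven subspace.
  Then $\bm\rho_{\bm Y}$ is fully steering.
\end{theorem}
\noindent
Alice's measurements here are those of the hidden matching problem \cite{BJK}.

\subsection{Examples from Pairs of Orthonormal Bases}

The explicit examples of \cite{BK} do not meet this hypothesis, since a column of the Gram matrix of an equiangular frame has $N - 1$ entries of equal magnitude.
Generic subspaces of dimension $N/2$ are uneven, but we have no closed formula for their pseudomoments.
We reconcile the two requirements by showing that the Gramian construction survives a small perturbation.
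For $\bm U \in \RR^{r \times r}$, let
\begin{equation}
  W(\bm U) := \{(\bm y, \bm U \bm y) : \bm y \in \RR^r\} \subset \RR^{2r}.
\end{equation}

\begin{theorem}
  \label{thm:exist}
  Let $r > 16$, and let $\bm H \in \sO(r)$ have all entries equal to $\pm r^{-1/2}$.
  For every $\bm U \in \sO(r)$ close enough to $\bm H$, there is a degree 4 pseudomoment matrix extending some $\bm X$ with $\range(\bm X) \subseteq W(\bm U)$.
  Moreover, $W(\bm U)$ is uneven for a dense set of $\bm U \in \sO(r)$.
\end{theorem}

\subsection{From Steering to Nonlocality}

Steering treats Bob's device as trusted, so in general it is weaker than nonlocality.
For the extreme forms of the two notions, the difference disappears once tensor powers are allowed.

\begin{theorem}
  \label{thm:amplify}
  Every fully nonlocal state is fully steering.
  Conversely, if $\bm\rho$ is fully steering, then $\bm\rho^{\otimes n}$ is fully nonlocal for all sufficiently large $n$.
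\end{theorem}
\noindent
Entangled pure states are fully steering \cite{SNC}, so this contains the many-copy theorem of \cite{Renner}.
From that work we take the link between full nonlocality and measurements that exclude states.
The idea that taking copies can make exclusion exact goes back to Pusey, Barrett, and Rudolph \cite{PBR}.
The new difficulty for mixed states is that the subspaces $S_{a|x}$ may overlap in pairs, so their tensor powers do not become nearly orthogonal.
For PPT states such overlaps are unavoidable (see Lemma~\ref{lem:overlap}).

\subsection{Applications}

\paragraph{Symmetric extensions.}
The PPT test is the first level of the Doherty--Parrilo--Spedalieri hierarchy \cite{DPS}, whose higher levels ask for PPT symmetric extensions to more parties.
Using pseudomoments of higher degree, we find that no fixed level excludes full nonlocality.

\begin{corollary}
  \label{cor:dps}
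  For every $k \geq 2$, there are $d$ and a state on $(\CC^d)^{\otimes k}$ that is supported on the symmetric subspace, is invariant under the transpose of each factor, and has a fully nonlocal two-party marginal.
\end{corollary}

\paragraph{Games that PPT states cannot win.}
Call a game \emph{decodable} if, for each $x$ and each pair of answers $a \neq a'$, there is a question $y$ to which no answer $b$ wins with both $a$ and $a'$.
Synchronous games are decodable, as is the magic square game.
The following elementary fact shows that our games had to be of another kind.

\begin{proposition}
  \label{prop:decodable}
  If a PPT state wins a decodable game $G$, then $\omega(G) = 1$.
\end{proposition}
\noindent
Our results do not decide whether PPT states allow device-independent key distribution, which is the revised Peres conjecture of \cite{AFL}.

\section{Notations}

Matrices and vectors are set in boldface and their entries in plain type.
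We write $\bm e_i$ for the standard basis vectors and $\sO(r)$ for the orthogonal group.
The norm $\|\cdot\|$ is the operator norm of a matrix or the Euclidean norm of a vector.
The Frobenius norm and inner product of matrices or tensors are $\|\cdot\|_F$ and $\la \cdot, \cdot \ra$.
The space of real symmetric $r \times r$ matrices is $\RR^{r \times r}_{\sym}$.

For a 4-tensor $\bm Z$ and a permutation $\pi$ of its four slots, $\bm Z^{\pi}$ is the permuted tensor.
The average of $\bm Z^\pi$ over all $\pi$ is $\sym(\bm Z)$, the orthogonal projection of $\bm Z$ onto the symmetric tensors.
In Section~\ref{sec:exist} and Appendix~\ref{app}, $\bm G \otimes \bm G'$ denotes the 4-tensor with entries $G_{ab}G'_{cd}$.
A symmetric 4-tensor $\bm T$ defines a bilinear form $\bm T[\bm G, \bm G'] := \la \bm T, \bm G \otimes \bm G' \ra$ on $\RR^{r \times r}_{\sym}$, which we identify with a self-adjoint operator on that space.

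\section{Steering with Pseudomoment Matrices: Theorem~\ref{thm:steer}}

Let $W \supseteq \range(\bm X)$ be uneven, and let $W_{\CC} \subseteq \CC^N$ be its complex span.
Alice's questions are the perfect matchings $\mu$ of $[N]$.
On question $\mu$ she measures in the orthonormal basis
\begin{equation}
  \left\{\tfrac{1}{\sqrt 2}(\bm e_i + s\bm e_j) : \{i, j\} \in \mu,\ i < j,\ s \in \{\pm 1\}\right\}.
\end{equation}

We first locate Bob's conditional states.
Fix an outcome $(i, j, s)$ with conditional state $\bm\sigma$, and put $\bm u = \bm e_i + s\bm e_j$ and $\bm w = \bm e_i - s\bm e_j$.
By the permutation symmetry of $\bm Y$, the following quadratic form expands like the polynomial $(\xi_i + s\xi_j)^2(\xi_i - s\xi_j)^2 = (\xi_i^2 - \xi_j^2)^2$:
\begin{equation}
  \bm w^\top \bm\sigma \bm w = \frac{(\bm u \otimes \bm w)^\top \bm Y (\bm u \otimes \bm w)}{2N^2} = \frac{Y_{iiii} - 2Y_{iijj} + Y_{jjjj}}{2N^2} = 0.
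\end{equation}
Also $\bm 0 \preceq \bm\sigma \preceq \bm X / N$ by Proposition~\ref{prop:state}.
Therefore
\begin{equation}
  \label{eq:support}
  \range(\bm\sigma) \subseteq \{\bm z \in W_{\CC} : z_i = s z_j\}.
\end{equation}

Now suppose that some $\bm z \neq \bm 0$ lies in the intersection \eqref{eq:steering}.
By \eqref{eq:support}, $\bm z \in W_{\CC}$, and every perfect matching has an edge $\{i, j\}$ with $z_i = \pm z_j$.
The real and imaginary parts of $\bm z$ have the same two properties, and one of them is nonzero.
So we may assume that $\bm z \in W$.

List the indices in increasing order of $|z_i|$, and match position $t$ with position $t + N/2$ for each $t \leq N/2$.
If some edge of this matching had $|z_i| = |z_j|$, then $N/2 + 1$ consecutive positions would share an absolute value.
This contradicts the unevenness of $W$ and proves the theorem. \qed

\section{Examples from Pairs of Orthonormal Bases: Theorem~\ref{thm:exist}}
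\label{sec:exist}

Let $N = 2r$ and $\bm U \in \sO(r)$.
Let $\bm v_1, \dots, \bm v_r$ be the standard basis of $\RR^r$, and let $\bm v_{r+1}, \dots, \bm v_{2r}$ be the rows of $\bm U$.
If $\bm V \in \RR^{r \times N}$ has these vectors as columns, then $W(\bm U) = \range(\bm V^\top)$.
Define
\begin{equation}
  \sD(\bm U) := \mathsf{span}\left\{\bm v_i \bm v_i^\top - \tfrac{1}{r}\bm I : i \in [N]\right\} \subset \RR^{r \times r}_{\sym}.
\end{equation}
The spanning matrices sum to zero over each of the two bases, so $\dim \sD(\bm U) \leq m := 2r - 2$.

\subsection{The Gram Vector Witness}

We build $\bm Y$ as a Gram matrix.
The next statement is a symmetric form of the description in \cite[Theorems 2.15 and 2.17]{BK}.

\begin{proposition}
  \label{prop:gram}
  Let $\bm T$ be a symmetric 4-tensor on $\RR^r$ that is psd on $\RR^{r \times r}_{\sym}$ and has $\sD(\bm U)$ in its kernel.
  Suppose that $t := \bm T[\bm v_1\bm v_1^\top, \bm v_1\bm v_1^\top] > 0$.
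  Then
  \begin{equation}
    Y_{ijk\ell} := t^{-1}\la \bm T, \bm v_i \otimes \bm v_j \otimes \bm v_k \otimes \bm v_\ell \ra
  \end{equation}
  is a degree 4 pseudomoment matrix, and it extends some $\bm X$ with $\range(\bm X) \subseteq W(\bm U)$.
\end{proposition}
\begin{proof}
  Permutation symmetry is inherited from $\bm T$.
  The matrix $\bm Y$ is the Gram matrix of the matrices $\frac12(\bm v_i\bm v_j^\top + \bm v_j\bm v_i^\top)$ under the psd form $t^{-1}\bm T$, so it is psd.
  Since $\bm v_k\bm v_k^\top - \bm v_1\bm v_1^\top \in \sD(\bm U)$, we have $Y_{ijkk} = Y_{ij11}$, and hence $Y_{iikk} = Y_{1111} = 1$.
  Finally, $Y_{ij11}$ is bilinear in $\bm v_i$ and $\bm v_j$, so $\bm X = \bm V^\top \bm\Sigma \bm V$ for some matrix $\bm\Sigma$.
\end{proof}

\subsection{The Unbiased Case}

For $\bm U = \bm H$ there is an explicit witness, of the same shape as the one given for equiangular tight frames in \cite[Theorem 2.19]{BK}:
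\begin{equation}
  \bm T_0 := 3\,\sym(\bm I \otimes \bm I) - 2\sum_{i = 1}^N \bm v_i^{\otimes 4}.
\end{equation}
Its quadratic form is
\begin{equation}
  \bm T_0[\bm G, \bm G] = (\Tr\,\bm G)^2 + 2\|\bm G\|_F^2 - 2\sum_{i = 1}^N (\bm v_i^\top \bm G \bm v_i)^2.
\end{equation}
Let $\sD_1$ and $\sD_2$ consist of the traceless matrices that are diagonal in the first and in the second basis.
These two spaces are orthogonal, because $\la \bm v_i, \bm v_j \ra^2 = 1/r$ for vectors in different bases.
Thus $\sD(\bm H) = \sD_1 \oplus \sD_2$ has dimension exactly $m$.

Decompose $\bm G = c\bm I + \bm G_1 + \bm G_2 + \bm G_\perp$, where $\bm G_1 \in \sD_1$, $\bm G_2 \in \sD_2$, and $\bm G_\perp$ is orthogonal to $\bm I$ and to $\sD(\bm H)$.
The sum of $(\bm v_i^\top \bm G \bm v_i)^2$ over the first basis is $rc^2 + \|\bm G_1\|_F^2$, and similarly for the second.
Hence
\begin{equation}
  \label{eq:T0}
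  \bm T_0[\bm G, \bm G] = r(r - 2)c^2 + 2\|\bm G_\perp\|_F^2.
\end{equation}
So $\bm T_0$ is psd, its kernel is $\sD(\bm H)$, and its other eigenvalues are at least $2$.
Also $\bm T_0[\bm v_1\bm v_1^\top, \bm v_1\bm v_1^\top] = 1 - 2/r > 0$.

\subsection{Proof of Theorem~\ref{thm:exist}}

A symmetric tensor has $\sD(\bm U)$ in its kernel exactly when it is orthogonal to
\begin{equation}
  \sJ(\bm U) := \left\{\sym(\bm Z) : \bm Z \in \sD(\bm U) \otimes \RR^{r \times r}_{\sym}\right\}.
\end{equation}
We will project $\bm T_0$ onto the orthogonal complement of this space.
The danger is that $\sJ(\bm U)$ might jump in dimension as $\bm U$ moves away from $\bm H$.
The first of the next two propositions excludes this, and the second supplies unevenness.
Both are proved in Appendix~\ref{app}.

\begin{proposition}
  \label{prop:rank}
  Let $\kappa := m\binom{r + 1}{2} - \binom{m}{2}$.
  If $\dim \sD(\bm U) = m$, then $\dim \sJ(\bm U) \leq \kappa$.
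  If $r > 16$, then $\dim \sJ(\bm H) = \kappa$.
\end{proposition}

\begin{proposition}
  \label{prop:generic}
  Let $r \geq 2$.
  The subspace $W(\bm U)$ is uneven for a dense set of $\bm U \in \sO(r)$, and also for Lebesgue-almost every $\bm U \in \RR^{r \times r}$.
\end{proposition}

Both $\sD(\bm U)$ and $\sJ(\bm U)$ are column spaces of matrices that depend continuously on $\bm U$, and rank is lower semicontinuous.
It follows that $\dim \sD(\bm U) = m$ near $\bm H$.
By Proposition~\ref{prop:rank}, it then follows that $\dim \sJ(\bm U) = \kappa$ near $\bm H$.
A continuous family of matrices of constant rank has continuous projections onto its column spaces.
So the orthogonal projections $\bm P_{\sD(\bm U)}$ and $\bm P_{\sJ(\bm U)}$ are continuous near $\bm H$.

Set
\begin{equation}
  \bm T(\bm U) := \bm T_0 - \bm P_{\sJ(\bm U)}\bm T_0.
\end{equation}
This is a symmetric tensor with $\sD(\bm U)$ in its kernel.
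It is continuous in $\bm U$, and $\bm T(\bm H) = \bm T_0$.
By \eqref{eq:T0}, the operator $\bm T(\bm U) + 2\bm P_{\sD(\bm U)}$ on $\RR^{r \times r}_{\sym}$ is positive definite at $\bm H$, and so also near $\bm H$.
Thus $\bm T(\bm U)$ is positive definite on $\sD(\bm U)^\perp$, and it is psd on the whole space.
The condition $t > 0$ persists near $\bm H$ as well.
Proposition~\ref{prop:gram} now gives the first claim of the theorem, and Proposition~\ref{prop:generic} gives the second. \qed

\section{From Steering to Nonlocality: Theorem~\ref{thm:amplify}}

\subsection{Proof of Theorem~\ref{thm:amplify}: Nonlocality to Steering}
\label{sec:easy}

Suppose that $\bm\rho$ wins $G$, and that for Alice's winning measurements some $\bm z \neq \bm 0$ lies in $S_{g(x)|x}$ for every $x$.
For each $y$, choose an answer $h(y)$ with $\bm z^* \bm B_{h(y)|y}\bm z > 0$.
Each $\bm\sigma_{g(x)|x}$ dominates a positive multiple of $\bm z\bm z^*$, so $p(g(x), h(y) \mid x, y) > 0$ for all $x$ and $y$.
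These answers must therefore always win, and $\omega(G) = 1$.
Hence a fully nonlocal state is fully steering.

\subsection{Proof of Theorem~\ref{thm:amplify}: Steering to Nonlocality}

Fix measurements satisfying \eqref{eq:steering}.
On $n$ copies, Alice receives $\bm x \in \sX^n$ and applies measurement $x_t$ to copy $t$.
If she obtains $\bm a \in \sA^n$, then Bob's state is supported on the range of
\begin{equation}
  \bm\Pi_{\bm a|\bm x} := \bm\Pi_{a_1|x_1} \otimes \cdots \otimes \bm\Pi_{a_n|x_n}.
\end{equation}
We need two lemmas.
The first says that, however one outcome is assigned to each question, no state of Bob's is compatible with many of the assigned outcomes.
The assignment need not treat the copies separately.

\begin{lemma}
  \label{lem:decay}
  There is $\eta > 0$ such that, for every $n$ and every function $g: \sX^n \to \sA^n$,
  \begin{equation}
    \left\|\EE_{\bm x}\, \bm\Pi_{g(\bm x)|\bm x}\right\| \leq \left(1 - \frac{\eta}{|\sX|}\right)^{n/2},
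  \end{equation}
  where $\bm x$ is uniform on $\sX^n$.
\end{lemma}
\begin{proof}
  Let $\sE = \sX \times \sA$.
  Define a measurement on one copy of Bob's space with outcomes in $\sE \cup \{\perp\}$ by
  \begin{equation}
    \bm F_{(x, a)} := \frac{\bm I - \bm\Pi_{a|x}}{2|\sE|}, \qquad \bm F_{\perp} := \bm I - \sum_{e \in \sE}\bm F_e.
  \end{equation}
  With $\bm\tau$ ranging over the states of that space, put
  \begin{equation}
    \eta := \min_{\bm\tau}\ \max_{x \in \sX}\ \min_{a \in \sA}\ \Tr(\bm\tau \bm F_{(x, a)}) \leq \tfrac12.
  \end{equation}
  Given $\bm\tau$, take $\bm z \neq \bm 0$ in its range.
  By \eqref{eq:steering}, there is some $x$ such that $\bm z \notin S_{a|x}$ for all $a$.
  For this $x$, all of the traces above are positive.
  By continuity and compactness, $\eta > 0$.

  Now let $\bm\tau$ be any state on $n$ copies of Bob's space.
  Measure every copy with $\bm F$, obtaining $b_1, \dots, b_n$, and draw $\bm x$ independently of these outcomes.
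  Write $e_t = (x_t, g(\bm x)_t)$, and let $E$ be the event that $b_t \neq e_t$ for all $t$.
  Since $\bm I - \bm F_{(x, a)} \succeq \bm\Pi_{a|x} \succeq \bm 0$,
  \begin{equation}
    \label{eq:event}
    \PP[E] = \EE_{\bm x}\, \Tr\Big(\bm\tau \bigotimes_{t = 1}^n (\bm I - \bm F_{e_t})\Big) \geq \Tr\big(\bm\tau\, \EE_{\bm x}\, \bm\Pi_{g(\bm x)|\bm x}\big).
  \end{equation}

  Conditionally on $b_1, \dots, b_{t-1}$, the outcome $b_t$ is distributed as the result of applying $\bm F$ to some state of copy $t$.
  So there is $x_t^\star \in \sX$, depending only on $b_1, \dots, b_{t-1}$, such that each outcome $(x_t^\star, a)$ has conditional probability at least $\eta$.
  Let $K$ be the number of $t$ with $x_t = x_t^\star$.

  We estimate two expectations.
  First fix $\bm x$, which fixes all of the $e_t$.
  Then
  \begin{equation}
    \EE\left[\bm 1\{b_t \neq e_t\}\,(1 - \eta)^{-\bm 1\{x_t = x_t^\star\}} \,\middle|\, b_1, \dots, b_{t-1}\right] \leq 1.
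  \end{equation}
  Applying this for $t = n, n - 1, \dots, 1$ gives $\EE[\bm 1_E (1 - \eta)^{-K}] \leq 1$.
  Next fix $b_1, \dots, b_n$, which fixes all of the $x_t^\star$.
  Then $K$ is binomial with parameters $n$ and $1/|\sX|$, so $\EE[(1 - \eta)^K] = (1 - \eta/|\sX|)^n$.
  By the Cauchy--Schwarz inequality,
  \begin{equation}
    \PP[E]^2 \leq \EE\big[\bm 1_E(1 - \eta)^{-K}\big]\ \EE\big[(1 - \eta)^K\big] \leq \left(1 - \frac{\eta}{|\sX|}\right)^n.
  \end{equation}
  Combining this with \eqref{eq:event} and maximizing over $\bm\tau$ proves the lemma.
\end{proof}

The second lemma converts such a bound into a measurement that excludes one of the subspaces without error.
Criteria of this kind for pure states appear in \cite{CFS,JRS}.

\begin{lemma}
  \label{lem:exclude}
  Let $\bm\Pi_1, \dots, \bm\Pi_M$ be orthogonal projections whose average $\overline{\bm\Pi}$ has norm at most $1/6$.
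  Then there is a measurement $\bm B_1, \dots, \bm B_M$ with $\bm B_i\bm\Pi_i = \bm 0$ for every $i$.
\end{lemma}
\begin{proof}
  Let $\bm Q_i = \bm I - \bm\Pi_i$, and define $\Lambda(\bm C) = \frac1M\sum_i \bm Q_i \bm C\bm Q_i$ on Hermitian matrices.
  Then
  \begin{equation}
    \bm C - \Lambda(\bm C) = \overline{\bm\Pi}\bm C + \bm C\overline{\bm\Pi} - \frac1M\sum_{i = 1}^M \bm\Pi_i\bm C\bm\Pi_i.
  \end{equation}
  The last average lies between $-\|\bm C\|\overline{\bm\Pi}$ and $\|\bm C\|\overline{\bm\Pi}$ in the psd order.
  So each of the three terms has norm at most $\|\bm C\|/6$, and $\|\bm C - \Lambda(\bm C)\| \leq \|\bm C\|/2$.

  The series $\bm C_0 := \sum_{k \geq 0}(\mathrm{id} - \Lambda)^k(\bm I)$ therefore converges, and $\Lambda(\bm C_0) = \bm I$.
  Moreover $\|\bm C_0 - \bm I\| \leq \sum_{k \geq 1}2^{-k} = 1$, so $\bm C_0 \succeq \bm 0$.
  The matrices $\bm B_i := \frac1M\bm Q_i\bm C_0\bm Q_i$ have the required properties.
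\end{proof}

We can now describe the game.
Take any $n$ for which the bound in Lemma~\ref{lem:decay} is at most $1/6$.
\begin{enumerate}
\item Alice receives $\bm x \in \sX^n$ and answers $\bm a \in \sA^n$.
\item Bob receives a function $g: \sX^n \to \sA^n$ and answers $\bm x' \in \sX^n$.
\item They lose if and only if $\bm x' = \bm x$ and $\bm a = g(\bm x)$.
\end{enumerate}
In words, Bob is shown a table of possible answers for Alice, and must point to an entry that does not describe what happened to her.

Classical players cannot always win.
A deterministic strategy for Alice is itself a function $g$.
Bob gives some answer $\bm x'$ to the question $g$, and the players lose on the pair of questions $(\bm x', g)$.

With $\bm\rho^{\otimes n}$ they never lose.
Alice measures as above.
On question $g$, Bob applies the measurement $(\bm B_{\bm x'|g})_{\bm x'}$ that Lemma~\ref{lem:exclude} provides for the projections $\bm\Pi_{g(\bm x')|\bm x'}$.
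The probability of losing on the questions $(\bm x, g)$ is
\begin{equation}
  \Tr\Big(\bm B_{\bm x|g}\bigotimes_{t = 1}^n \bm\sigma_{g(\bm x)_t|x_t}\Big).
\end{equation}
This is zero, since the tensor product is supported on the range of $\bm\Pi_{g(\bm x)|\bm x}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

A Hadamard matrix of order $20$ exists, by Paley's construction over the field with $19$ elements.
By Theorem~\ref{thm:exist}, there is thus a degree 4 pseudomoment matrix $\bm Y$ with $N = 40$ for which $\range(\bm X)$ lies in an uneven subspace $W$ of dimension $20$.
By Proposition~\ref{prop:state} and Theorem~\ref{thm:steer}, the state $\bm\rho_{\bm Y}$ is PPT, fully steering, and supported on $W_{\CC} \otimes W_{\CC}$.

Write it in a real orthonormal basis of $W$, and compress Alice's measurements to $W_{\CC}$.
This gives a fully steering PPT state $\bm\rho$ on $\CC^{20} \otimes \CC^{20}$.
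Its tensor powers are PPT, and by Theorem~\ref{thm:amplify} they are eventually fully nonlocal.

Finally, if $\bm\rho^{\otimes n}$ wins $G$, then $\bm\rho^{\otimes n\ell}$ wins the $\ell$-fold parallel repetition of $G$.
When $\omega(G) < 1$, the classical value of this repetition tends to zero as $\ell \to \infty$ by Raz's theorem \cite{Raz}. \qed

\section{Applications}

\subsection{Symmetric Extensions: Corollary~\ref{cor:dps}}

A \emph{pseudoexpectation of degree $D$} is a linear functional $\tEE$ on real polynomials of degree at most $D$, with $\tEE[1] = 1$ and $\tEE[q^2] \geq 0$ whenever $\deg q \leq D/2$.
It \emph{satisfies} an equation $f = 0$ if $\tEE[fq] = 0$ whenever $\deg(fq) \leq D$.
In place of Theorem~\ref{thm:exist}, we use the following special case of the lower bound of Ghosh, Jeronimo, Jones, Potechin, and Rajendran for the planted affine planes problem.

\begin{proposition}[\cite{GJJPR}]
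  Fix $D$, and let $\bm U \in \RR^{r \times r}$ have independent $\mathcal{N}(0, 1/r)$ entries.
  With probability tending to one as $r \to \infty$, there is a pseudoexpectation of degree $D$ in variables $\bm y \in \RR^r$ that satisfies $y_i^2 = 1$ and $(\bm U\bm y)_i^2 = 1$ for all $i \in [r]$.
\end{proposition}

Take $D = 2k$.
By Proposition~\ref{prop:generic}, we may choose such a $\bm U$ with $W(\bm U)$ uneven.
Put $N = 2r$ and $\bm\xi = (\bm y, \bm U\bm y)$, and define
\begin{equation}
  \bm\rho_k := N^{-k}\,\tEE\big[(\bm\xi\bm\xi^\top)^{\otimes k}\big].
\end{equation}
This matrix is psd, and its entries are unchanged by every permutation of its $2k$ indices.
It is therefore supported on the symmetric subspace and invariant under each partial transpose.

Since $\tEE$ satisfies $\xi_i^2 = 1$, the matrix $\bm\rho_k$ has trace one.
Its two-party marginal is $\bm\rho_{\bm Y}$, for the degree 4 pseudomoment matrix $Y_{i_1i_2i_3i_4} = \tEE[\xi_{i_1}\xi_{i_2}\xi_{i_3}\xi_{i_4}]$.
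The range of $\bm X = \tEE[\bm\xi\bm\xi^\top]$ lies in $W(\bm U)$.
By Theorems~\ref{thm:steer} and~\ref{thm:amplify}, $\bm\rho_{\bm Y}^{\otimes n}$ is fully nonlocal for some $n$.
Then $\bm\rho_k^{\otimes n}$, regrouped as a state of $k$ parties of dimension $d = N^n$, has all of the stated properties. \qed

\subsection{Decodable Games: Proposition~\ref{prop:decodable}}

The PPT condition forces the supports arising from any two of Alice's measurements to fit together.

\begin{lemma}
  \label{lem:overlap}
  If $\bm\rho$ is PPT, then $S_{a|x} = \sum_{a'}(S_{a|x} \cap S_{a'|x'})$ for all $x$, $x'$, and $a$.
\end{lemma}
\begin{proof}
  Write $\Phi(\bm C) = \Tr_A((\bm C \otimes \bm I)\bm\rho) = \Tr_A((\bm C^\top \otimes \bm I)\bm\rho^{\Gamma})$.
  Let $\bm A \succeq \bm 0$, and let $\bm w$ be orthogonal to the range of $\Phi(\bm A)$.
  Then
  \begin{equation}
    \Tr\big((\bm A \otimes \bm w\bm w^*)\bm\rho\big) = \Tr\big((\bm A^\top \otimes \bm w\bm w^*)\bm\rho^\Gamma\big) = 0.
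  \end{equation}
  All of the matrices here are psd, so $(\bm A \otimes \bm w^*)\bm\rho = \bm 0$ and $(\bm A^\top \otimes \bm w^*)\bm\rho^\Gamma = \bm 0$.
  For any $\bm C$, the first identity gives $\bm w^*\Phi(\bm C\bm A) = \bm 0$ and the second gives $\bm w^*\Phi(\bm A\bm C) = \bm 0$.

  It follows that the range of $\Phi(\bm A_{a|x}\bm A_{a'|x'})$ lies in $S_{a|x} \cap S_{a'|x'}$.
  These matrices sum over $a'$ to $\bm\sigma_{a|x}$, which proves the lemma.
\end{proof}

Suppose that a PPT state wins a decodable game.
Given $x$ and $a \neq a'$, take $y$ as in the definition, and let $\bm B$ be the sum of $\bm B_{b|y}$ over the answers $b$ that win with $a$.
Then $\bm B$ acts as the identity on $S_{a|x}$ and as zero on $S_{a'|x}$, so these subspaces are orthogonal.
Hence, for each $x$, the $\bm\Pi_{a|x}$ are mutually orthogonal and sum to the projection onto the support of Bob's marginal.

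By Lemma~\ref{lem:overlap}, all of the $\bm\Pi_{a|x}$ then commute.
A common eigenvector in the support of Bob's marginal lies in $S_{g(x)|x}$ for some $g$ and every $x$.
The argument of Section~\ref{sec:easy} now gives $\omega(G) = 1$. \qed

\begin{thebibliography}{99}

\bibitem{AFL} R.~Arnon-Friedman and F.~Leditzky. Upper bounds on device-independent quantum key distribution rates and a revised Peres conjecture. \emph{IEEE Trans. Inf. Theory} 67, 2021.

\bibitem{AH} R.~Augusiak and P.~Horodecki. Bound entanglement maximally violating Bell inequalities. \emph{Phys. Rev. A} 74, 010305, 2006.

\bibitem{BK} A.~S. Bandeira and D.~Kunisky. A Gramian description of the degree 4 generalized elliptope. arXiv:1812.11583, 2018.

\bibitem{BJK} Z.~Bar-Yossef, T.~S. Jayram, and I.~Kerenidis. Exponential separation of quantum and classical one-way communication complexity. \emph{SIAM J. Comput.} 38, 2008.

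\bibitem{BBT} G.~Brassard, A.~Broadbent, and A.~Tapp. Quantum pseudo-telepathy. \emph{Found. Phys.} 35, 2005.

\bibitem{CFS} C.~M. Caves, C.~A. Fuchs, and R.~Schack. Conditions for compatibility of quantum-state assignments. \emph{Phys. Rev. A} 66, 062111, 2002.

\bibitem{DPS} A.~C. Doherty, P.~A. Parrilo, and F.~M. Spedalieri. Complete family of separability criteria. \emph{Phys. Rev. A} 69, 022308, 2004.

\bibitem{EPR} A.~C. Elitzur, S.~Popescu, and D.~Rohrlich. Quantum nonlocality for each pair in an ensemble. \emph{Phys. Lett. A} 162, 1992.

\bibitem{GJJPR} M.~Ghosh, F.~G. Jeronimo, C.~Jones, A.~Potechin, and G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. In \emph{FOCS}, 2020.

\bibitem{HNW} A.~W. Harrow, A.~Natarajan, and X.~Wu. Limitations of semidefinite programs for separable states and entangled games. \emph{Commun. Math. Phys.} 366, 2019.

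\bibitem{HHH} M.~Horodecki, P.~Horodecki, and R.~Horodecki. Mixed-state entanglement and distillation: is there a ``bound'' entanglement in nature? \emph{Phys. Rev. Lett.} 80, 5239, 1998.

\bibitem{JRS} N.~Johnston, V.~Russo, and J.~Sikora. Tight bounds for antidistinguishability and circulant sets of pure quantum states. \emph{Quantum} 9, 2025.

\bibitem{Liu} Y.~Liu, H.~Y. Chung, E.~Z. Cruzeiro, J.~R. Gonzales-Ureta, R.~Ramanathan, and A.~Cabello. Equivalence between face nonsignaling correlations, full nonlocality, all-versus-nothing proofs, and pseudotelepathy. \emph{Phys. Rev. Research} 6, 2024.

\bibitem{Masanes} Ll.~Masanes. Asymptotic violation of Bell inequalities and distillability. \emph{Phys. Rev. Lett.} 97, 050503, 2006.

\bibitem{Mermin} N.~D. Mermin. Simple unified form for the major no-hidden-variables theorems. \emph{Phys. Rev. Lett.} 65, 3373, 1990.

\bibitem{MGHG} T.~Moroder, O.~Gittsovich, M.~Huber, and O.~G\"uhne. Steering bound entangled states: a counterexample to the stronger Peres conjecture. \emph{Phys. Rev. Lett.} 113, 050404, 2014.

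\bibitem{PV} K.~F. P\'al and T.~V\'ertesi. Family of Bell inequalities violated by higher-dimensional bound entangled states. \emph{Phys. Rev. A} 96, 022123, 2017.

\bibitem{Peres} A.~Peres. All the Bell inequalities. \emph{Found. Phys.} 29, 1999.

\bibitem{PBR} M.~F. Pusey, J.~Barrett, and T.~Rudolph. On the reality of the quantum state. \emph{Nature Phys.} 8, 2012.

\bibitem{Rao} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.

\bibitem{Renner} M.~J. Renner, E.~P. Lobo, A.~Konderak, R.~Augusiak, and A.~Ac\'in. All pure entangled states can lead to fully nonlocal correlations. arXiv:2604.26605, 2026.

\bibitem{SB} G.~Singh and M.~Banik. On the structure of low-rank PPT entangled states violating Peres conjecture. arXiv:2610.19905, 2026.

\bibitem{SNC} P.~Skrzypczyk, M.~Navascu\'es, and D.~Cavalcanti. Quantifying Einstein--Podolsky--Rosen steering. \emph{Phys. Rev. Lett.} 112, 180404, 2014.

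\bibitem{VB} T.~V\'ertesi and N.~Brunner. Disproving the Peres conjecture by showing Bell nonlocality from bound entanglement. \emph{Nature Commun.} 5, 5297, 2014.

\bibitem{WW} R.~F. Werner and M.~M. Wolf. Bell's inequalities for states with positive partial transpose. \emph{Phys. Rev. A} 61, 062102, 2000.

\bibitem{YO} S.~Yu and C.~H. Oh. Family of nonlocal bound entangled states. \emph{Phys. Rev. A} 95, 032111, 2017.

\end{thebibliography}

\appendix

\section{Proofs of Results on Pairs of Bases}
\label{app}

\subsection{Proof of Proposition~\ref{prop:rank}}

When $\dim \sD(\bm U) = m$, the space $\sD(\bm U) \otimes \RR^{r \times r}_{\sym}$ has dimension $m\binom{r + 1}{2}$.
The map $\sym$ annihilates the tensors $\bm D \otimes \bm D' - \bm D' \otimes \bm D$ with $\bm D, \bm D' \in \sD(\bm U)$, which span a subspace of dimension $\binom{m}{2}$.
This proves the upper bound.

For equality at $\bm H$, take $\bm Z \in \sD(\bm H) \otimes \RR^{r \times r}_{\sym}$ orthogonal to all of those tensors.
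It is enough to show that
\begin{equation}
  \label{eq:injective}
  6\|\sym(\bm Z)\|_F^2 \geq \left(1 - \frac{4}{\sqrt r}\right)\|\bm Z\|_F^2.
\end{equation}
Since $\sD(\bm H) = \sD_1 \oplus \sD_2$, we may write
\begin{equation}
  \bm Z = \sum_{i = 1}^N \bm v_i\bm v_i^\top \otimes \bm S_i,
\end{equation}
where the $\bm S_i$ are symmetric and sum to zero over each basis.
The contributions of the two bases are orthogonal, so $\|\bm Z\|_F^2 = \sum_i \|\bm S_i\|_F^2$.

The tensor $\bm Z$ is invariant under the transpositions $(12)$ and $(34)$.
Thus $\la \bm Z, \bm Z^\pi \ra$ depends only on whether $\pi(\{1, 2\})$ meets $\{1, 2\}$ in two, zero, or one element.
These cases account for $4$, $4$, and $16$ permutations respectively, and so
\begin{equation}
  \label{eq:cosets}
  6\|\sym(\bm Z)\|_F^2 = 6\la \bm Z, \sym(\bm Z) \ra = \|\bm Z\|_F^2 + \la \bm Z, \bm Z^{(13)(24)} \ra + 4\la \bm Z, \bm Z^{(23)} \ra.
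\end{equation}

Only the component of $\bm Z$ in $\sD(\bm H) \otimes \sD(\bm H)$ contributes to the middle term.
By our choice of $\bm Z$, that component is invariant under $(13)(24)$.
So the middle term is nonnegative.

For the last term, we compute
\begin{equation}
  \la \bm Z, \bm Z^{(23)} \ra = \sum_{i, j = 1}^N \la \bm v_i, \bm v_j \ra \la \bm S_i\bm v_j, \bm S_j\bm v_i \ra.
\end{equation}
Pairs in the same basis contribute $\sum_i \|\bm S_i\bm v_i\|^2 \geq 0$.
Writing $i \not\sim j$ for ordered pairs in different bases, the remaining terms have total absolute value at most
\begin{equation}
  \frac{1}{\sqrt r}\sum_{i \not\sim j}\frac{\|\bm S_i\bm v_j\|^2 + \|\bm S_j\bm v_i\|^2}{2} = \frac{1}{\sqrt r}\sum_{i = 1}^N \|\bm S_i\|_F^2 = \frac{\|\bm Z\|_F^2}{\sqrt r}.
\end{equation}
Substituting into \eqref{eq:cosets} gives \eqref{eq:injective}. \qed

\subsection{Proof of Proposition~\ref{prop:generic}}

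For any $\bm U \in \RR^{r \times r}$, define $\bm v_1, \dots, \bm v_{2r}$ as in Section~\ref{sec:exist}.
Suppose that $W(\bm U)$ is not uneven.
Then there are a set $I \subset [2r]$ of size $r + 1$, signs $(s_i)_{i \in I}$, and a vector $\bm y \neq \bm 0$ such that $s_i\la \bm v_i, \bm y \ra$ takes the same value for all $i \in I$.
Fix $i_0 \in I$, and let $\Delta_{I, \bm s}(\bm U)$ be the determinant of the $r$ vectors $s_i\bm v_i - s_{i_0}\bm v_{i_0}$ with $i \in I \setminus \{i_0\}$.
This is a polynomial in $\bm U$, and it vanishes exactly when such a $\bm y$ exists.

There are finitely many pairs $(I, \bm s)$, and each of the two components of $\sO(r)$ is a connected real-analytic manifold.
Both claims therefore follow if no $\Delta_{I, \bm s}$ vanishes identically on either component.

Split $I$ into $I_1 \subseteq [r]$ and $I_2 \subseteq \{r + 1, \dots, 2r\}$.
Both parts are nonempty, and $|I_2| = r - |I_1| + 1$.
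Pick $a_0 \in I_1$.
Choose the rows of $\bm U$ indexed by $I_2$ so that the vectors $s_j\bm v_j$ with $j \in I_2$ are
\begin{equation}
  -s_{a_0}\bm e_{a_0} \qquad \text{and} \qquad \bm e_a \ \text{ for } a \in [r] \setminus I_1.
\end{equation}
These are orthonormal, so they can be completed to some $\bm U \in \sO(r)$.
Suppose that $s_i\la \bm v_i, \bm y \ra = c$ for all $i \in I$.
Then $s_{a_0}y_{a_0}$ equals both $c$ and $-c$, so $c = 0$, and hence every coordinate of $\bm y$ is zero.
Thus $\Delta_{I, \bm s}(\bm U) \neq 0$.

To reach the other component when $|I_2| < r$, negate a row of $\bm U$ not indexed by $I_2$.
When $|I_2| = r$, replace one of the vectors $\bm e_a$ above by $-\bm e_a$, which is possible because $r \geq 2$.
Neither change affects the argument. \qed

\end{document}
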